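# A one-sided Liouville theorem for the nonlinear stochastic heat equation, up to the polymer threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Joseph, Khoshnevisan, Kim and Mueller classified the annealed invariant measures of $\partial_tu=\Delta u+\sigma(u)\eta$ that have bounded second moments, when $\sigma$ has a small Lipschitz constant. We allow any Lipschitz constant and assume only that $\limsup_{|z|\to\infty}|\sigma(z)/z|$ is below the critical coupling of the associated directed polymer. This threshold cannot be raised. We construct invariant measures $\nu_\theta$, $\theta\in\mathbb R$, and prove that an invariant measure is a mixture of them if and only if the large-scale averages of its negative part are tight. In particular, every nonnegative invariant measure is such a mixture. We also prove a complete convergence theorem and the spatial ergodicity of $\nu_\theta$. The latter disproves part of a conjecture of the same authors.

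## 1. Introduction

We study
$$\partial_tu=\Delta u+\sigma(u)\eta,\qquad x\in\mathbb R^d,\tag{1}$$
in the mild Itô–Walsh sense [D]. The function $\sigma$ is Lipschitz. The noise $\eta$ is centered Gaussian on $\mathbb R\times\mathbb R^d$, with covariance $\delta_0(t-s)\Lambda(x-y)$. As in [JKKM], $\Lambda\neq0$ is a nonnegative, positive-definite tempered measure. It is the Fourier transform of a measure $\mu$ with $\int(1+|\xi|^2)^{-1}\mu(d\xi)<\infty$.

Write $p_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$, $P_tf=p_t*f$, and
$$k(t)=(p_{2t}*\Lambda)(0),\qquad \mathcal E=\int_0^\infty k(t)\,dt=\frac12\int\frac{\mu(d\xi)}{|\xi|^2}.$$

### Previous results

The standard weak-noise condition is
$$\mathcal E<\infty\quad\text{and}\quad \mathrm{Lip}(\sigma)^2\,\mathcal E<1.\tag{WN}$$
Invariant measures were constructed under conditions of this type in [GL, CE, COTX], among other works.

The best classification for general $\sigma$ that I know of is the main theorem of Joseph, Khoshnevisan, Kim and Mueller [JKKM]. It assumes (WN) and concerns invariant fields with $\sup_xE|u_0(x)|^2<\infty$ that are *annealed*, meaning $\sup_x\operatorname{Var}P_tu_0(x)\to0$. For each mean $\theta$ there is exactly one such law $\nu_\theta$. These laws are time-ergodic, spatially stationary and mutually singular. Spatial ergodicity is proved there under a stronger condition, and Conjecture 1 of [JKKM] predicts that (WN) is not sufficient for it.

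Under (WN) and $\sigma(0)=0$, H. Chen [C] classifies the noise-adapted stationary solutions with bounded second moments, also on more general spaces. He records as open whether the measures of [JKKM] exhaust the invariant measures for general $\sigma$.

On the lattice, Shiga [S] and Cox and Greven [CG] classify translation-invariant equilibria in the second-moment regime. For linear $\sigma$, Greven and den Hollander [GH] do so up to the critical coupling. For linear $\sigma$ and small coupling, Hurth, Khanin and Navarro Lameda [HKN] prove uniqueness, up to scaling, of positive stationary solutions of subexponential growth. For critical branching processes, a classification without translation invariance is due to Bramson, Cox and Greven [BCG].

### New results

Let $W_t=W_t^\beta$ be the total mass at time $t$ of the solution of $\partial_tZ=\Delta Z+\beta Z\eta$ started from $\delta_0$. This nonnegative martingale is the partition function of the directed polymer (see [MSZ]). Define
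$$\beta_c=\sup\{\beta\ge0:\ \mathbb P(W_\infty^\beta>0)>0\},\qquad \ell_\sigma=\limsup_{|z|\to\infty}\frac{|\sigma(z)|}{|z|}.$$

Our state space is the separable Fréchet space
$$\mathbb S=\{f\in L^1_{\rm loc}(\mathbb R^d):\ P_n|f|(0)<\infty\text{ for all }n\ge1\},$$
with norms $P_n|f|(0)$. Equation (1) defines a Markov process on $\mathbb S$ (Section 2). We write $u^f$ for the solution started from $f$.

Call a random element $u_0$ of $\mathbb S$ *tame* if
$$\lim_{K\to\infty}\limsup_{t\to\infty}\mathbb P\big(P_t(|u_0|-K)^+(0)>a\big)=0\quad\text{for all }a>0.$$
Every field with uniformly integrable one-point marginals is tame.

**Theorem 1.** *Let $\sigma$ be Lipschitz with $\ell_\sigma<\beta_c$. There is $q\in(1,2]$ such that the following hold.*

**(a) Stationary solutions.** *For each $\theta\in\mathbb R$, the solution started from $\theta$ at time $s$ converges in $L^1(\Omega)$ at each $(t,x)$, as $s\to-\infty$, to a limit $X_\theta(t,x)\in L^q(\Omega)$ with mean $\theta$. Moreover,*
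$$\lim_{r\to\infty}\sup_x\|P_rX_\theta(t)(x)-\theta\|_q=0.$$
*The law $\nu_\theta$ of $X_\theta(t)$ is invariant and mixing in time. It is stationary and ergodic in space. The $\nu_\theta$ are mutually singular.*

**(b) Classification.** *For an invariant probability measure $\nu$ on $\mathbb S$, the following are equivalent:*

- *(i) $\nu=\nu_\pi:=\int\nu_\theta\,\pi(d\theta)$ for some probability measure $\pi$ on $\mathbb R$;*
- *(ii) the random variables $P_tf^-(0)$, $t\ge1$, are tight under $\nu(df)$.*

*The measure $\pi$ is unique: it is the limit law of $P_tf(0)$. The measure $\nu_\pi$ is time-ergodic exactly when $\pi$ is a point mass.*

**(c) Complete convergence.** *For every $K<\infty$,*
$$\lim_{t\to\infty}\ \sup_{\|f\|_\infty\le K}\ \sup_xE\big|u^f(t,x)-X_{P_tf(x)}(t,x)\big|=0.\tag{2}$$
*Let $u_0$ be tame and independent of $\eta$, and put $\Theta_t=P_tu_0(0)$. Then $u(t)-X_{\Theta_t}(t)\to0$ in probability in $\mathbb S$. The law of $u(t)$ converges if and only if the law of $\Theta_t$ does. If $\Theta_t\Rightarrow\pi$, the limit is $\nu_\pi$.*

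**Proposition 2.**

*(a) $\beta_c>0$ if and only if $\mathcal E<\infty$. In that case $\beta_c>\mathcal E^{-1/2}$, strictly.*

*(b) If $\sigma(z)=\beta z$ with $\beta>\beta_c$, every solution with tame initial data tends to $0$ in probability in $\mathbb S$. Hence $\beta_c$ cannot be replaced by a larger number in Theorem 1.*

These results improve the main theorem of [JKKM] in three ways.

1. **The equation.** The hypothesis $\ell_\sigma<\beta_c$ is strictly weaker than (WN) for every $\Lambda$ with $\mathcal E<\infty$, even for linear $\sigma$. It places no restriction on $\mathrm{Lip}(\sigma)$. For such $\Lambda$ it covers every Lipschitz $\sigma$ of sublinear growth.

2. **The measures.** No annealing, moment or translation-invariance assumption is made. Condition (ii) holds whenever $\sup_xE[u_0(x)^-]<\infty$, and trivially for nonnegative fields. So all invariant fields in the class of [JKKM] are mixtures of the $\nu_\theta$, which answers the question in [C]. Some condition is necessary: for $\sigma\equiv1$, the field $X_0(0,x)+x_1$ is invariant and is not a mixture.

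3. **Spatial ergodicity.** It holds throughout, and in particular under (WN). This refutes the prediction quoted above.

The change of state space loses nothing. The law on $\mathbb S$ of an invariant field in the sense of [JKKM] determines its finite-dimensional distributions, since these are those of $u(1,\cdot)$. The borderline case $\ell_\sigma=\beta_c$ is not treated here.

The usual $L^2$ contraction is unavailable in this range. We replace it by a Doeblin-type inequality in $L^1$, valid for any Lipschitz constant (Lemma 5). That inequality reduces the problem to large-scale averages, which we control by comparing signed solutions with the polymer (Proposition 7).

## 2. Finite-time estimates

Fix a Lipschitz constant $L>0$ for $\sigma$. We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$, and
$$\langle g,g'\rangle_\Lambda=\iint g(y)g'(y')\Lambda(y-y')\,dy\,dy':=\int\Lambda(dz)\int g(y+z)g'(y)\,dy,$$
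with seminorm $\|\cdot\|_\Lambda$. Since $\Lambda\ge0$, $|g|\le g'$ implies $\|g\|_\Lambda\le\|g'\|_\Lambda$.

The function $k(t)=\|p_t\|_\Lambda^2$ is nonincreasing and locally integrable, and $0\le p_{2t}*\Lambda\le k(t)$. We also use the elementary bounds
$$P_t|f|(x)\le2^{d/2}e^{|x|^2/4t}P_{2t}|f|(0),\qquad \|\nabla P_tf\|_\infty\le Ct^{-1/2}\|f\|_\infty.\tag{3}$$

For bounded $f$, the map $(s,y)\mapsto u^f(s,y)\in L^2(\Omega)$ is bounded and continuous on each $(0,t]\times\mathbb R^d$ [D]. We always take jointly measurable versions of random fields.

**Lemma 3.** *Let $f,g$ be bounded and deterministic. If $f\ge g$, then $u^f(t,x)\ge u^g(t,x)$ a.s. If $\sigma\ge0$, then*
$$\operatorname{Cov}\big(\varphi_1(u^f(t,x)),\varphi_2(u^f(t,y))\big)\ge0$$
*for all nondecreasing Lipschitz functions $\varphi_1,\varphi_2$.*

These are the known comparison and association principles (cf. [CH, CKNP]). The appendix proves them under the present hypotheses.

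**Lemma 4.** *There is $\lambda>0$ such that, for bounded $f\ge g$, $\phi=f-g$ and $w=u^f-u^g$,*
$$E[w(t,x)w(t,x')]\le\tfrac{10}9e^{\lambda t}P_t\phi(x)P_t\phi(x').\tag{4}$$

*Proof.* Define
$$\mathcal K\psi_t(x,x')=\int_0^t\!\!\iint p_{t-s}(x-y)p_{t-s}(x'-y')\psi_s(y,y')\Lambda(y-y')\,dy\,dy'\,ds,$$
and let $H_t(x,x')=e^{\lambda t}P_t\phi(x)P_t\phi(x')$. The identity
$$p_{t-s}(x-y)p_s(y-z)=p_t(x-z)\,p_{s(t-s)/t}\big(y-z-\tfrac st(x-z)\big)$$
gives
$$\mathcal KH_t\le H_t\int_0^te^{-\lambda(t-s)}k\Big(\frac{s(t-s)}t\Big)ds\le 2H_t\int_0^\infty e^{-\lambda s}k(s/2)\,ds.$$
The last step uses $k(s(t-s)/t)\le k(s/2)+k((t-s)/2)$ and the monotonicity of $k$.

Choose $\lambda$ so that $L^2\mathcal KH\le H/10$ for every $\phi\ge0$. By the Itô isometry, the left side $\psi$ of (4) satisfies $\psi\le H+L^2\mathcal K\psi$. Iterate this inequality. The remainder tends to zero because $\psi$ is bounded on finite time intervals. ∎

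For arbitrary bounded $f,g$ we have $|u^f-u^g|\le u^{f\vee g}-u^{f\wedge g}$. Hence $\|u^f(t,x)-u^g(t,x)\|_2\le C_tP_t|f-g|(x)$ and
$$E|u^f(t,x)-u^g(t,x)|\le P_t|f-g|(x).\tag{5}$$
Bounded functions are dense in $\mathbb S$, so $f\mapsto u^f$ extends by continuity to $\mathbb S$. The mild equation, the Markov property, the comparison principle, (4) and (5) all pass to the limit. This is the usual solution for rough initial data [CH].

Define $\tau>0$ by $\frac{10}9e^{\lambda\tau}=\frac54$.

**Lemma 5 (Doeblin-type inequality).** *Let $r=n\tau$ with $n\ge1$ an integer, and let $\delta=2^{-n}$. For all $f,g\in\mathbb S$,*
$$E|u^f(r,x)-u^g(r,x)|\le(1-\delta)P_r|f-g|(x)+\delta\,|P_r(f-g)(x)|.$$

*Proof.* Put $\phi=f-g$ and $w=u^f-u^g=w_1-w_2$, where $w_1=u^f-u^{f\wedge g}$ and $w_2=u^g-u^{f\wedge g}$. Fix $s\ge0$ and write
$$P_sw_i(\tau)(x)=a_iU_i,\qquad a_1=P_{s+\tau}\phi^+(x),\quad a_2=P_{s+\tau}\phi^-(x),$$
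with $U_i=1$ if $a_i=0$.

We have $U_i\ge0$ and $EU_i=1$, and (4) gives $\operatorname{Var}U_i\le1/4$. So $E(1-U_i)^+\le1/4$, and therefore $E(U_1\wedge U_2)\ge1/2$. Since $a_1U_1\wedge a_2U_2\ge(a_1\wedge a_2)(U_1\wedge U_2)$,
$$E|P_sw(\tau)(x)|\le a_1+a_2-a_1\wedge a_2=\tfrac12P_{s+\tau}|\phi|(x)+\tfrac12|P_{s+\tau}\phi(x)|.$$

Let $A_j=E|P_{r-j\tau}w(j\tau)(x)|$. The last inequality, the Markov property and (5) give $A_{j+1}\le\frac12P_r|\phi|(x)+\frac12A_j$. Iterating $n$ times proves the lemma. ∎

## 3. The polymer below $\beta_c$

Let $Z_{s,t}(y,x)$ solve the linear equation with coupling $\beta$, started from $\delta_y$ at time $s$. Its Wiener chaos series converges in $L^2$ by the computation in Lemma 4, with $\|Z_{s,t}(y,x)\|_2\le Ce^{C(t-s)}p_{t-s}(x-y)$. We use the following standard properties.

- $Z$ is nonnegative, depends only on the noise in $(s,t]$, and satisfies the Chapman–Kolmogorov equation.
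- For all $x,y$, the ratio $Z_{s,t}(y,x)/p_{t-s}(x-y)$ has the law of $B_{t-s}$, where $B_T:=Z_{0,T}(0,0)/p_T(0)$.
- Both $\int Z_{s,t}(y,x)\,dx$ and $\int Z_{s,t}(y,x)\,dy$ have the law of $W_{t-s}$.

The last two follow from the chaos series and the invariance in law of $\eta$ under translations, shears $(t,x)\mapsto(t,x+tv)$ and time reversal.

**Lemma 6.** *If $0<\beta<\beta_c$, then $\sup_T\|B_T\|_q<\infty$ for some $q\in(1,2]$. Moreover, $W_t\to W_\infty$ in $L^q$, and $\mathcal E<\infty$.*

Step 1 below is Junk's stopping-time argument [J1]. For lattice polymers, point-to-point $L^q$ bounds are proved in [J2, JL]. Step 2 gives a route that needs no decay rate for $\Lambda$. It is inspired by the tensorization of strong data-processing inequalities [PW].

*Proof. Step 1: a criterion.* Let $(F_T)$ be either $(W_T)$ or $(B_T)$, at any coupling. Let $(\mathcal F_s)$ be the filtration of the noise. Then $F_{s,T}=E[F_T\mid\mathcal F_s]$ is a continuous $L^2$ martingale. Let $\varrho$ be the first time it hits a level $K>1$. We claim that
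$$\kappa:=\sup_TK\,\mathbb P(\varrho\le T)<1\quad\Longrightarrow\quad\sup_TEF_T^q<\infty\ \text{ for some }q\in(1,2].\tag{6}$$

Put $a_T=\sup_{t\le T}EF_t^q$, which is finite. For $s<T$, the Chapman–Kolmogorov equation writes $F_T$ as $F_{s,T}$ times an average of variables distributed as $F_{T-s}$. The weights are $\mathcal F_s$-measurable, and the variables are independent of $\mathcal F_s$. By Jensen's inequality,
$$E[F_T^q\mid\mathcal F_s]\le a_TF_{s,T}^q.$$
This extends to stopping times $s\le T$ by discrete approximation and continuity. Splitting according to whether $\varrho\le T$ gives $a_T\le K^q+\kappa K^{q-1}a_T$. Taking $q$ close to $1$ proves (6).

Choose $\beta'>\beta$ with $\mathbb P(W^{\beta'}_\infty>0)>0$. For $W^{\beta'}$, optional stopping gives
$$K\,\mathbb P(\varrho<\infty)=1-E[W^{\beta'}_\infty;\varrho=\infty],$$
which is less than $1$ for large $K$. So $A:=\sup_t\|W^{\beta'}_t\|_{q'}<\infty$ for some $q'>1$.

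*Step 2: entropy of the bridge.* Put $\rho=\beta/\beta'$. For a time interval $J$, let $O_J$ be the Ornstein–Uhlenbeck operator that multiplies the $n$th chaos of the noise in $J$ by $\rho^n$. It preserves positivity and contracts $L^p$ for $p\ge1$. Applied to $Z$, it changes the coupling on $J$ from $\beta'$ to $\beta$. In particular, $\|W_t^\beta\|_{q'}\le A$.

Fix $T$. Set $J_j=(2^{-j}T,2^{1-j}T]$ and $G_j=O_{(0,2^{-j}T]}B_T^{\beta'}$. Then $G_0=B^\beta_T$ and $G_{j-1}=O_{J_j}G_j$. Let $\bar G_j$ be the conditional expectation of $G_j$ given the noise outside $J_j$.

Write $\operatorname{Ent}G=E[G\log G]-EG\log EG$. The Gaussian logarithmic Sobolev inequality implies that the Ornstein–Uhlenbeck operator with parameter $\rho$ contracts entropy by the factor $\rho^2$ [BGL, Chapter 5]. Applying this conditionally on the noise outside $J_j$ gives
$$\operatorname{Ent}G_{j-1}\le\rho^2\operatorname{Ent}G_j+(1-\rho^2)\operatorname{Ent}\bar G_j.\tag{7}$$

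In $\bar G_j$, the propagator across $J_j$ is the heat kernel $p_{2^{-j}T}\le2^{jd/2}p_T(0)$. Hence $\bar G_j\le2^{jd/2}W'W''$, where $W'$ and $W''$ are the point-to-line partition functions before and after $J_j$. They are independent and have $L^{q'}$ norms at most $A$. Since $E\bar G_j=1$, Jensen's inequality gives
$$\operatorname{Ent}\bar G_j\le\frac{\log E\bar G_j^{q'}}{q'-1}\le Cj,$$
with $C$ independent of $T$.

Also $\operatorname{Ent}G_j\le\log E(B_T^{\beta'})^2$ for all $j$. Iterating (7) therefore yields
$$\sup_T\operatorname{Ent}B^\beta_T\le C\sum_{j\ge1}j\rho^{2j-2}<\infty.$$

*Step 3: conclusion.* By Step 2, $(B_T^\beta)$ is uniformly integrable. For this family, $K\,\mathbb P(\varrho\le T)=E[B_T;\varrho\le T]$ and $\mathbb P(\varrho\le T)\le1/K$. So (6) applies for large $K$, and $\sup_T\|B_T\|_q<\infty$.

Since $W_T$ is an average of variables distributed as $B_T$, the martingale $W$ converges in $L^q$. Finally, by Jensen's inequality and the Burkholder–Davis–Gundy inequality,
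$$\beta\,\mathcal E^{1/2}\le\beta\,E\Big(\int_0^\infty\|Z_{0,s}(0,\cdot)\|_\Lambda^2\,ds\Big)^{1/2}=E\langle W\rangle_\infty^{1/2}<\infty.\qquad∎$$

## 4. Comparing signed fields with the polymer

Fix $0<\beta<\beta_c$, and let $q$ be as in Lemma 6. The next proof is an interpolation in the spirit of Kahane [K] and of Cox, Fleischmann and Greven [CFG]. We use a convex function of two variables, which absorbs both an additive term in the noise coefficient and changes of sign.

**Proposition 7.** *Let $0<\ell<\beta$. There are $C<\infty$ and a function $\varepsilon(r)\to0$ as $r\to\infty$, depending only on $\ell,\beta,\Lambda$, with the following property.*

*Let $b$ be predictable, and bounded and continuous as a map $(0,t]\times\mathbb R^d\to L^2(\Omega)$. Put*
$$w_s(x)=\int_0^s\!\!\int p_{s-s'}(x-y)\,b_{s'}(y)\,\eta(ds'\,dy).$$
*Let $h_s=P_sh_0$, where $h_0>0$ is bounded and deterministic. Suppose that for all $0<s\le t$ and all $y,y'$,*
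$$|b_s(y)|\le h_s(y)+\ell|w_s(y)|,\qquad E[w_s^+(y)w_s^-(y')]\le h_s(y)h_s(y').\tag{8}$$
*Then for all $r\ge0$ and all $x$,*
$$\|P_rw_t(x)\|_q\le\min\big\{Ch_{t+r}(x),\ \varepsilon(r)\|h_0\|_\infty\big\}.$$

*Proof.* By $L^2$-continuity we may assume $r>0$. Dividing $b,w,h$ by a constant, we may assume $h_{t+r}(x)=1$.

*The interpolation.* Let $Y_v\ge0$ solve the linear equation with coupling $\beta$ and $Y_0=p_r(x-\cdot)$, driven by a copy $\tilde\eta$ of the noise that is independent of $(\eta,b)$. On the triangle $s,v\ge0$, $s+v\le t$, set
$$N(s,v)=\int w_s\,P_{t-s-v}Y_v\,dy,\qquad M(v)=\int h_{t-v}Y_v\,dy.$$
Note that $M(0)=1$. The stochastic Fubini theorem gives two facts.

- Given $Y$, the process $N(\cdot,v)$ is a martingale with $\eta$-integrand $b_sP_{t-s-v}Y_v$.
- Given $w$, the processes $N(s,\cdot)$ and $M$ are martingales with $\tilde\eta$-integrands $\beta R_1$ and $\beta R_2$, where $R_1=Y_vP_{t-s-v}w_s$ and $R_2=Y_vh_{t-v}$.

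Let $\Phi(n,m)=(1+n^2+m^2)^{q/2}$ and $\psi(m)=\Phi(0,m)$. The function $\Phi$ is convex with bounded Hessian, and
$$0\le\Phi_{11},\Phi_{22}\le q(1+m^2)^{q/2-1}\le\frac{\psi''(m)}{q-1}.\tag{9}$$
Put $g(s,v)=E\Phi(N(s,v),M(v))$. Itô's formula gives
$$\partial_sg=\tfrac12E\big[\Phi_{11}\|b_sP_{t-s-v}Y_v\|_\Lambda^2\big],\qquad
\partial_vg=\tfrac{\beta^2}2\sum_{i,j=1}^2E\big[\Phi_{ij}\langle R_i,R_j\rangle_\Lambda\big].$$

By (4) and independence, each of the three martingale integrands, evaluated at $y$, has $L^2(\Omega)$ norm at most a constant times $p_{r+t}(x-y)$. Each is also $L^2(\Omega)$-continuous in $(s,v)$ where $s>0$. By dominated convergence, both derivatives are bounded on the triangle and continuous where $s>0$. Integrating along $s+v=t'$ and letting $t'\uparrow t$, we obtain
$$E\Phi(P_rw_t(x),1)-E\psi(M(t))=\int_0^t(\partial_sg-\partial_vg)(s,t-s)\,ds.\tag{10}$$

*The integrand.* On the line $s+v=t$ we drop the time indices, so that $R_1=wY$ and $R_2=hY$. Choose $\alpha\in(0,1)$ with $(1+\alpha)\ell^2\le(1-\alpha)\beta^2$. The first condition in (8) gives
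$$\|bY\|_\Lambda^2\le(1+\alpha)\ell^2\big(\|wY\|_\Lambda^2+4\langle w^+Y,w^-Y\rangle_\Lambda\big)+(1+\alpha^{-1})\|hY\|_\Lambda^2.$$
Since $\Phi_{12}^2\le\Phi_{11}\Phi_{22}$,
$$\sum_{i,j}\Phi_{ij}\langle R_i,R_j\rangle_\Lambda\ge(1-\alpha)\Phi_{11}\|wY\|_\Lambda^2-\alpha^{-1}\Phi_{22}\|hY\|_\Lambda^2.$$
So $\Phi_{11}\|wY\|^2_\Lambda$ enters $\partial_sg-\partial_vg$ with a nonpositive coefficient. By (9),
$$\partial_sg-\partial_vg\le C\,E\big[\psi''(M)\big(\|hY\|_\Lambda^2+\langle w^+Y,w^-Y\rangle_\Lambda\big)\big]\le2C\,E\big[\psi''(M)\|hY\|_\Lambda^2\big].$$
The last step uses the second condition in (8) and the independence of $w$ from $(M,Y)$.

Itô's formula for $M$ gives
$$D:=E\psi(M(t))-\psi(1)=\frac{\beta^2}2\int_0^tE\big[\psi''(M(v))\|h_{t-v}Y_v\|_\Lambda^2\big]dv.$$
Therefore (10) implies
$$E\Phi(P_rw_t(x),1)-\Phi(0,1)\le CD.\tag{11}$$

*The bounds.* The variable $M(t)$ is an average of variables distributed as $B_t$, with probability weights $p_r(x-z)p_t(z-y)h_0(y)\,dz\,dy$. Lemma 6 gives $\|M(t)\|_q\le C$. Hölder's inequality then gives $D\le C\|M(t)-1\|_q$.

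For each $a>0$ there is $C_a$ with $|n|^q\le a+C_a(\Phi(n,1)-\Phi(0,1))$ for all $n$. By (11),
$$E|P_rw_t(x)|^q\le\inf_{a>0}\big(a+CC_a\|M(t)-1\|_q\big).\tag{12}$$
This proves the first bound.

For the second, replace $h_0$ by the constant $\|h_0\|_\infty$, which preserves (8). After normalization, $h\equiv1$. Then $M(t)-1$ has the law of the conditional expectation of $W_{r+t}-W_r$ given the noise after time $r$. So $\|M(t)-1\|_q\le\|W_\infty-W_r\|_q$, which tends to $0$. Now apply (12). ∎

## 5. Bounds uniform in time

Assume $\ell_\sigma<\beta_c$. Fix $\ell_\sigma<\ell<\beta<\beta_c$, with $q$ as above, and take $c>0$ with $|\sigma(z)|\le c+\ell|z|$.

**Proposition 8.** *There are $C<\infty$ and $\varepsilon_*(r)\to0$ such that, for all $t,r>0$ and all $x$,*
$$\|u^f(t,x)\|_q\le C\big(1+P_t|f|(x)\big)\qquad(f\in\mathbb S),\tag{13}$$
$$\|P_ru^f(t)(x)-P_{t+r}f(x)\|_q\le\varepsilon_*(r)(1+\|f\|_\infty)\qquad(f\text{ bounded}).\tag{14}$$

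*Proof.* By (5) and Fatou's lemma we may assume that $f$ is bounded. It suffices to write $u^f(s)-P_sf$ as a fixed linear combination of fields that satisfy (8), with $h_s=C(1+P_s|f|)$ and with some fixed constant less than $\beta$ in the role of $\ell$.

*Case 1: $\sigma$ has no zero.* Changing the signs of $\sigma$ and $\eta$ if necessary, assume $\sigma>0$. Let $w_s=u^f(s)-P_sf$. Its noise coefficient satisfies $|b_s|\le c+\ell P_s|f|+\ell|w_s|$. Both $w^+$ and $-w^-$ are nondecreasing functions of $u^f$, so Lemma 3 gives
$$E[w_s^+(y)w_s^-(y')]\le E|w_s(y)|\;E|w_s(y')|.\tag{15}$$

First take $f=0$, and let $m(t)=\sup_{s\le t}\sup_yE|u^0(s,y)|$, which is finite. On $[0,t]$, condition (8) holds with $h\equiv c+m(t)$. Choose $r\in\tau\mathbb N$ with $\varepsilon(r)\le1/2$. Proposition 7 gives
$$E|P_ru^0(t)(x)|\le\tfrac12(c+m(t)).$$
Use Lemma 5 to compare $u^0$ on $[t,t+r]$ with the solution restarted from $0$ at time $t$:
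$$E|u^0(t+r,x)|\le m(r)+(1-\delta)m(t)+\tfrac\delta2(c+m(t)).$$
Hence $m(T)\le m(r)+c+(1-\delta/2)m(T)$ for every $T$, and so $m(\infty)<\infty$.

For general $f$, (5) gives $E|w_s|\le m(\infty)+2P_s|f|$. Together with (15), this verifies (8).

*Case 2: $\sigma$ has a zero.* Translating $u$ by a constant, which affects only the constants, assume $\sigma(0)=0$. Put
$$S=u^{f^+}-u^{-f^-}+2c/\ell.$$
By comparison, $u^{-f^-}\le0\le u^{f^+}$ and $u^{-f^-}\le u^f\le u^{f^+}$. So $|u^f|\le S$, and the noise coefficients of both $S$ and $u^f$ are at most $\ell S$ in absolute value.

Choose $a\in(0,1)$ with $\ell':=\ell(1+a)/(1-a)<\beta$. Let $V$ be either $S$ or $S+au^f$. Then $V\ge0$, its noise coefficient satisfies $|b|\le\ell'V$, and $EV_s\le C(1+P_s|f|)$.

For $w=V-EV$ we have $w^+\le V$, $w^-\le EV$ and $|b|\le\ell'EV+\ell'|w|$. So (8) holds with $\ell'$ in place of $\ell$. The difference of the two fields $w$ is $a(u^f(s)-P_sf)$, as required. ∎

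## 6. Proof of Theorem 1

Write $\varepsilon_K(r)=(1+K)\varepsilon_*(r)$. Whenever Lemma 5 is used, $r\in\tau\mathbb N$ and $\delta=2^{-r/\tau}$.

### Part (a)

We use the pullback construction, as in [GL]. Let $|\theta|\le K$, and let $V_s$ be the solution started from $\theta$ at time $s$. For $s'<s\le t$ put
$$e(t)=\sup_xE|V_{s'}(t,x)-V_s(t,x)|.$$
By (5), $e$ is nonincreasing, and by (13), $e(s)\le C(1+K)$. Lemma 5 and (14) give $e(t+r)\le(1-\delta)e(t)+2\delta\varepsilon_K(r)$. Hence
$$e(t)\le C(1+K)(1-\delta)^{\lfloor(t-s)/r\rfloor}+2\varepsilon_K(r).\tag{16}$$
Let $s\to-\infty$ and then $r\to\infty$. This shows that $V_s(t,x)$ converges in $L^1$ to some $X_\theta(t,x)$, uniformly in $x$ and in $|\theta|\le K$. The limit has mean $\theta$.

By Fatou's lemma, (13) and (14), we have $X_\theta(t,x)\in L^q$ and
$$\|P_rX_\theta(t)(x)-\theta\|_q\le\varepsilon_K(r)\qquad\text{for all }r>0.\tag{17}$$
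By comparison,
$$E|X_\theta(t,x)-X_{\theta'}(t,x)|=|\theta-\theta'|.\tag{18}$$
In particular, $\theta\mapsto\nu_\theta$ is weakly continuous.

The field $X_\theta$ is an adapted function of $\eta$ that commutes with space-time shifts. By (5), $X_\theta(t)$ is the solution started at any earlier time $s$ from $X_\theta(s)$. So $\nu_\theta$ is invariant and spatially stationary. The noise is mixing under time shifts, and hence so is $X_\theta$.

For spatial ergodicity it likewise suffices to treat $\eta$. For $\phi,\phi'\in C_c^\infty(\mathbb R^{1+d})$,
$$\big|\operatorname{Cov}\big(\eta(\phi),\eta(\phi'(\cdot,\cdot-x))\big)\big|\le C(p_2*\Lambda)(x).$$
By the Gaussian formula, the same bound holds, with another constant, for the covariance of the corresponding exponentials $e^{i\eta(\cdot)}$. The average of $p_2*\Lambda$ over $\{|x|\le R\}$ is at most $Ck(1+R^2/2)$, which tends to $0$ because $\mathcal E<\infty$. The exponentials span a dense subspace of the $L^2$ space of the noise. So the spatial shifts are ergodic, and in fact weakly mixing.

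Finally, let $\theta\ne\theta'$. By (17), there is a sequence $r_j\to\infty$ along which $P_{r_j}f(0)\to\theta$ for $\nu_\theta$-a.e. $f$, and $P_{r_j}f(0)\to\theta'$ for $\nu_{\theta'}$-a.e. $f$. So the two measures are singular.

We record one more consequence of (17):
$$\text{under }\nu_\pi,\quad P_tf(0)\Rightarrow\pi\ \text{ as }t\to\infty.\tag{19}$$
Thus $\pi\mapsto\nu_\pi$ is injective.

### Part (c)

Let $\|f\|_\infty\le K$. Fix $(t,x)$, and put $\theta=P_tf(x)$ and $e_s(y)=E|u^f(s,y)-u^\theta(s,y)|\le2K$. Lemma 5 and (14) give, for $s\ge r$,
$$e_s\le(1-\delta)P_re_{s-r}+\delta\big(|P_sf-\theta|+2\varepsilon_K(r)\big).$$
Iterating $n$ times, for $t>nr$, yields
$$e_t(x)\le2K(1-\delta)^n+2\varepsilon_K(r)+\max_{0\le j<n}P_{jr}|P_{t-jr}f-\theta|(x).$$
Since $\theta=P_{jr}(P_{t-jr}f)(x)$, the gradient bound in (3) shows that the last term is at most $CK\sqrt{nr/(t-nr)}$. Let $t\to\infty$, then $n\to\infty$, then $r\to\infty$. Together with (16), this proves (2). Denote the double supremum in (2) by $\zeta_K(t)$.

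Now let $f\in\mathbb S$. Truncate $f$ to $[-K,K]$, and apply (5), (2), (18) and (3):
$$E|u^f(t,x)-X_{P_tf(0)}(t,x)|\le Ce^{|x|^2/4t}P_{2t}(|f|-K)^+(0)+\zeta_K(t)+\frac{CK|x|}{\sqrt t}.$$
Integrate this against $p_n(x)\,dx$, for $t\ge2n$, and apply it conditionally on $u_0=f$. If $u_0$ is tame, letting $t\to\infty$ and then $K\to\infty$ shows that $u(t)-X_{\Theta_t}(t)\to0$ in probability in $\mathbb S$.

The law of $X_{\Theta_t}(t)$ is $\nu_{\pi_t}$, where $\pi_t$ is the law of $\Theta_t$. Since $|\Theta_t|\le K+P_t(|u_0|-K)^+(0)$, tameness makes $(\pi_{t_j})$ tight for every sequence $t_j\to\infty$. If $\pi_{t_j}\Rightarrow\pi$, then the law of $u(t_j)$ converges to $\nu_\pi$, by continuity of $\theta\mapsto\nu_\theta$. The remaining assertions of (c) follow from the injectivity of $\pi\mapsto\nu_\pi$.

This argument also shows that *every tame invariant law is of the form $\nu_\pi$.*

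### Part (b)

Under $\nu_\theta$, the mean of $P_t|f|(0)$ is at most $C(1+|\theta|)$. So (i) implies (ii).

Assume (ii). Let $f$ have law $\nu$ and be independent of $\eta$, and let $u=u^f$. It suffices to show that $f$ is tame. Put $A_t^\pm=P_tf^\pm(0)$ and $A_t=A_t^++A_t^-$.

*Step 1: $(A_t)_{t\ge1}$ is tight.* Let $Q=P_1u(t-1)(0)$. By invariance, its law does not depend on $t$. Given $f$, it has mean $A_t^+-A_t^-$, and by (13) its $L^q$ norm is at most $C(1+A_t)$.

On the event $\{A_t^+\ge2A_t^-+2\}$, this mean is at least $A_t^+/2$ and this norm is at most $2CA_t^+$. On that event, Hölder's inequality gives
$$\tfrac14A_t^+\le E[Q;\,Q\ge A_t^+/4\mid f]\le2CA_t^+\,\mathbb P(Q\ge A_t^+/4\mid f)^{1-1/q}.$$
So the conditional probability is at least a constant $c_0>0$. Therefore
$$\mathbb P(A_t^+>R)\le\mathbb P(2A_t^-+2>R)+c_0^{-1}\,\mathbb P(Q>R/4).$$
By (ii), the right side tends to $0$ as $R\to\infty$, uniformly in $t\ge1$.

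*Step 2: tameness.* By invariance, $P_t(|f|-K)^+(0)$ has the same law as $P_t(|u(4t)|-K)^+(0)$. By (3), $P_{4t}|f|(y)\le2^{d/2}e^{|y|^2/16t}A_{8t}$. Using (13) and $q\le2$, we get
$$\begin{aligned}
E\big[P_t(|u(4t)|-K)^+(0)\mid f\big]&\le CK^{1-q}\int p_t(y)\big(1+P_{4t}|f|(y)\big)^q\,dy\\
&\le C'K^{1-q}(1+A_{8t})^q.
\end{aligned}$$
Step 1 and Markov's inequality show that $f$ is tame. This proves (i).

The uniqueness and description of $\pi$ are (19). If $\pi$ is not a point mass, then $\nu_\pi$ is a nontrivial convex combination of two distinct invariant measures, so it is not ergodic. Each $\nu_\theta$ is ergodic by (a). ∎

## 7. Proof of Proposition 2

**(a)** By Lemma 6, $\beta_c>0$ implies $\mathcal E<\infty$.

Conversely, let $\mathcal E<\infty$, and put $\Gamma=\int_0^\infty p_{2s}\,ds$. Since $\mathcal E=\int\Gamma\,d\Lambda$, we must have $d\ge3$ and $\Gamma(y)=c_d|y|^{2-d}$. Define
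$$\mathcal G\phi(x)=\int\Gamma(x-y)\phi(y)\,\Lambda(dy).$$
The chaos series gives $EW_t^2\le\sum_{n\ge0}\beta^{2n}\mathcal G^n1(0)$.

The function
$$g(x)=\mathcal G1(x)=\int\cos(\xi\cdot x)\,\frac{\mu(d\xi)}{2|\xi|^2}$$
is continuous and positive definite, with $0\le g\le g(0)=\mathcal E$. The measure $g\Lambda$ is then also positive definite, so
$$\sup_x\mathcal G^21(x)=\mathcal Gg(0)=\int\Gamma g\,d\Lambda=:\gamma\le\mathcal E^2.$$
Thus $W$ is bounded in $L^2$ whenever $\beta^4\gamma<1$, and $\beta_c\ge\gamma^{-1/4}$.

Suppose that $\gamma=\mathcal E^2$. Then $\Lambda$ is carried by $H=\{g=g(0)\}$, which is the closed subgroup of periods of $g$. Since $\Lambda=-2\Delta g$ is $H$-invariant, it is a Haar measure on $H$. Its restriction to the identity component of $H$ is therefore a positive multiple of Lebesgue measure on a linear subspace, or an atom at $0$. In either case $\int|y|^{2-d}\Lambda(dy)=\infty$, a contradiction. Hence $\gamma<\mathcal E^2$, and $\beta_c>\mathcal E^{-1/2}$.

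**(b)** The variable $u^1(t,0)$ has the law of $W_t$, so it tends to $0$ in probability. By (4) and the conditional Paley–Zygmund inequality,
$$\mathbb P\big(u^1(t+n,0)>a/2\big)\ge c_n\,\mathbb P\big(P_nu^1(t)(0)>a\big)$$
for some $c_n>0$. So $u^1(t)\to0$ in probability in $\mathbb S$.

For $f\in\mathbb S$ and $\phi=(|f|-K)^+$, linearity and comparison give $|u^f|\le Ku^1+u^\phi$. Also $E\,P_nu^\phi(t)(0)=P_{n+t}\phi(0)$. Conditioning on $u_0=f$ and using tameness finishes the proof. ∎

**Remark.** The proof of (a) shows that the linear equation stays bounded in $L^2$ slightly beyond (WN). So the converse assertion in [JKKM, Lemma 2.3] does not hold as stated. The recursion used there for $E[u(t,0)u(t,x)]$ omits the dependence on $x$. This does not affect the main theorem of [JKKM].

## Appendix. Proof of Lemma 3

Both assertions are preserved under $L^2$ limits, so we approximate twice.

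*Smoothing the noise.* Let $u_\epsilon$ solve (1) with the noise $\eta_\epsilon=p_\epsilon*\eta$, whose spatial covariance $p_{2\epsilon}*\Lambda$ is smooth, bounded and nonnegative. Integrating $g$ against $\eta_\epsilon$ amounts to integrating $P_\epsilon g$ against $\eta$. The operator $P_\epsilon$ contracts $\|\cdot\|_\Lambda$ and converges strongly to the identity.

Hence $e_\epsilon(t,x)=\|u_\epsilon(t,x)-u(t,x)\|_2$ is bounded on finite time intervals, uniformly in $\epsilon$ and $x$, and for each $(t,x)$,
$$e_\epsilon(t,x)^2\le o(1)+2L^2\int_0^t\|p_{t-s}(x-\cdot)\,e_\epsilon(s,\cdot)\|_\Lambda^2\,ds.$$
Let $e(t)=\sup_{s\le t}\sup_x\limsup_{\epsilon\to0}e_\epsilon(s,x)$. Fatou's lemma gives $e(t)^2\le2L^2\int_0^tk(t-s)e(s)^2\,ds$, so $e=0$. We may therefore replace $\eta$ by $\eta_\epsilon$ and $u$ by $u_\epsilon$.

*Discretizing time.* Let $h=t/n$ and $\xi_j(y)=\int_{jh}^{(j+1)h}\eta_\epsilon(ds,y)$. Let $\chi$ denote truncation to $[-1/L,1/L]$. Define
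$$U_0=f,\qquad U_{j+1}=P_h\big(U_j+\sigma(U_j)\chi(\xi_j)\big).$$
The map $z\mapsto z+\sigma(z)\chi(\xi)$ is nondecreasing, so $U_n(x)$ is nondecreasing in $f$. If $\sigma\ge0$, it is also nondecreasing in the fields $\xi_j$.

Pitt's theorem [P] states that bounded nondecreasing functions of a Gaussian vector with nonnegative covariances are nonnegatively correlated. Approximate each continuous field $\xi_j$ by step functions that use finitely many of its values. By dominated convergence, the covariance inequality holds for $U_n$. It remains to show that $U_n(x)\to u(t,x)$ in $L^2$.

We have
$$U_i=P_{ih}f+\sum_{j<i}P_{(i-j)h}\big(\sigma(U_j)\chi(\xi_j)\big).$$
Put $[s]=h\lfloor s/h\rfloor$ and $d_j=\sup_y\|U_j(y)-u(jh,y)\|_2^2$. The formula for $U_i$ arises from the mild equation for $u(ih)$ by four successive replacements: $u(s)$ by $u([s])$, then $p_{ih-s}$ by $p_{ih-[s]}$, then $\xi_j$ by $\chi(\xi_j)$, and then $u(jh)$ by $U_j$.

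By orthogonality of martingale increments, Minkowski's inequality and boundedness of the covariance, the four mean-square errors are at most constant multiples of
$$\int_0^t\sup_y\|u(s,y)-u([s],y)\|_2^2\,ds,\qquad\int_0^t\sup_{0\le a\le h}\|p_{s+a}-p_s\|_{L^1(\mathbb R^d)}^2\,ds,$$
$$n\,E|\xi_0(0)-\chi(\xi_0(0))|^2,\qquad h\sum_{j<i}d_j.$$
As $n\to\infty$, the first two tend to zero by dominated convergence, and the third by the Gaussian tail bound. The discrete Gronwall inequality gives $d_n\to0$. ∎
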